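\documentclass[12pt,twoside]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\BR}{{\bf R}}
\newcommand{\BZ}{{\bf Z}}
\newcommand{\lieg}{{\mathfrak g}}
\newcommand{\liep}{{\mathfrak p}}
\newcommand{\lieq}{{\mathfrak q}}
\newcommand{\lier}{{\mathfrak r}}
\newcommand{\lies}{{\mathfrak s}}
\newcommand{\liel}{{\mathfrak l}}
\newcommand{\lieu}{{\mathfrak u}}
\newcommand{\lien}{{\mathfrak n}}
\newcommand{\liea}{{\mathfrak a}}
\newcommand{\CW}{{\mathcal W}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\varepsilon}
\newenvironment{Pf}[1][Proof]{\medskip\noindent{\bf #1: }}{$\diamondsuit$\medskip}

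\begin{document}
\title{A Ferrand--Obata theorem for all parabolic geometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a dichotomy for closed parabolic geometries modeled on $G/P$, with $G$ simple of any real rank. Either the norms of the differentials of all automorphisms are bounded away from zero, or the geometry is flat and is covered by the universal cover of $G/P$. The geometry need not be analytic, regular, or normal. This extends the contraction theorem behind the results of Ferrand, Obata, Webster, and Schoen to conformal and CR structures of every signature, where contraction does not imply flatness locally. As applications, we globalize several flatness theorems for higher order fixed points, and we show that only the model and its relatives carry actions of abelian groups or cocompact lattices of maximal rank.
\end{abstract}
\maketitle

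\section{Introduction}

The conformal group of a closed Riemannian manifold is compact unless the manifold is the round sphere. This theorem of Ferrand \cite{ferrand} and Obata \cite{obata} has an analogue for strictly pseudoconvex CR structures, due to Webster \cite{webster} and Schoen \cite{schoen}. Frances \cite{frances.rank1} placed both within a theorem on parabolic geometries of real rank one. The common mechanism is contraction. An unbounded sequence of automorphisms shrinks an open set to a point, and this can happen only on the homogeneous model.

In higher rank, noncompactness of the automorphism group says much less, even when the group is essential. Frances found closed, essential, conformally flat Lorentzian manifolds of infinitely many topological types \cite{frances.klein}. He also found closed essential conformal manifolds which are not flat, in every signature $(p,q)$ with $p,q\geq 2$ \cite{frances.pq}. Case, Curry, and Matveev gave similar CR examples \cite{ccm}.

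The positive results in higher rank are mainly of two kinds. Some identify the manifold globally, but require a large group: a connected group of maximal rank \cite{fz}, \cite{bfm}, or a lattice of maximal rank acting conformally or projectively \cite{pec1}, \cite{pec2}. Others start from a single flow. \v Cap and Melnick \cite{cm}, following Nagano and Ochiai \cite{no}, showed that many types of higher order fixed points force the curvature to vanish on an open set; see also \cite{mn} and \cite{kt}. Erickson \cite{erickson} obtained global conclusions for isolated higher order fixed points of almost c-projective, almost quaternionic, and almost CR structures.

In this article we show that, on closed manifolds, contraction alone characterizes the model in every rank.

\subsection{Background}

\subsubsection{Parabolic geometries}

Let $G$ be a Lie group with simple Lie algebra $\lieg$, whose adjoint representation has finite kernel. Fix a $|k|$--grading $\lieg=\lieg_-\oplus\lieg_0\oplus\liep_+$ and a parabolic subgroup $P$ with Lie algebra $\liep=\lieg_0\oplus\liep_+$. A \emph{parabolic geometry} is a smooth Cartan geometry $(M,B,\om)$ of type $(\lieg,P)$; our reference is \cite{cs}. Thus $\pi:B\to M$ is a principal $P$--bundle, whose points we call \emph{frames}, and $\om\in\Omega^1(B,\lieg)$ is a Cartan connection.

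For $Y\in\lieg$, let $\tilde Y$ be the vector field with $\om(\tilde Y)=Y$, and let $\exp(b,Y)$ be the image of $b$ under its time-one flow. The curvature is an equivariant function $\ka:B\to\Lambda^2\lieg^*\otimes\lieg$, which vanishes when an element of $\liep$ is inserted. The group $\Aut(M)$ of bundle automorphisms preserving $\om$ acts properly on $B$.

\begin{definition}
A parabolic geometry is \emph{standard} if $\ka=0$ and all the vector fields $\tilde Y$ are complete.
\end{definition}

A connected standard geometry is a quotient of the universal cover of $G/P$ by a discrete group of automorphisms (see \cite[ch 5]{sharpe}).

In the proofs we assume that $G$ is the connected adjoint group and $P=N_G(\liep)$. To arrange this, extend the structure group to the normalizer of $\liep$ in $\Aut(\lieg)$, and then restrict it to the inner automorphisms. The second step replaces $M$ by a finite cover, possibly disconnected, to which all automorphisms lift. If one component of this cover is standard, then so is the original connected geometry.

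Fix a maximal compact subgroup $K$, a maximal split abelian subgroup $A=\exp\liea$, and a minimal parabolic subgroup $R\leq P$ containing $A$, all compatible with the grading. Let $\lien$ be the sum of the negative restricted root spaces, so that $\lieg=\lien\oplus\lier$. Then $\om$ is also a Cartan connection on
$$\hat\pi:B\to\hat M=B/R,$$
with model $X=G/R$. We always assume that $M$ is closed, so $\hat M$ is closed. We fix a Riemannian metric on $\hat M$ and a reduction $B_K\subset B$ of $\hat\pi$ to $K\cap R$. The manifold $B_K$ is compact. The spaces $X$ and $G/P$ carry $K$--invariant metrics, and both base points are denoted $o$.

\subsubsection{Rolling paths}

Paths are Lipschitz. Let $g$ be a path in $G$ starting at $1$, and let $b\in B$. We write $b\star g$ for the path $c$ in $B$ with $c(0)=b$ and $\om(c')=g^{-1}g'$, provided it exists on the whole interval. Then $g$ is the \emph{development} of $c$.

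A path $\gamma$ from $o$ in $X$ or in $G/P$ \emph{rolls from $b$} if $b\star g$ exists for one, hence every, lift $g$ of $\gamma$. In this case, for $m\in G$ with $m.o=\gamma(1)$, put
$$b[\gamma,m]=(b\star g)(1)\cdot g(1)^{-1}m .$$
This frame does not depend on the lift. If $p$ fixes $o$ and $f\in\Aut(M)$, then
\begin{equation}\label{eq.rules}
\begin{gathered}
b[\gamma,mp]=b[\gamma,m]p,\qquad (bp)[\gamma,m]=b[p\gamma,pm],\\
f(b[\gamma,m])=f(b)[\gamma,m].
\end{gathered}
\end{equation}
A path in $\hat M$ has a horizontal lift to $B_K$ for a fixed principal connection. The development of this lift is bounded in terms of the length of the path.

To avoid repeated extraction of subsequences, we fix a nonprincipal ultrafilter on the positive integers. All limits in $n$ are taken along it, and ``almost all $n$'' refers to it. In particular, every sequence in a compact set converges. \emph{Bounded} means relatively compact.

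A sequence of paths $\gamma_n$ of bounded length is \emph{tame at $b$} if, for almost all $n$, the path $\gamma_n$ rolls from $b$, and the frames $b[\gamma_n|_{[0,t]},k]$ with $k\in K$ lie in a compact set independent of $n$ and $t$.

\begin{lemma}\label{lem.roll}
\begin{enumerate}
\item There are $\eps_0>0$ and a compact set $B_1\subset B$ such that every path $\gamma$ of length less than $\eps_0$ rolls from every $b\in B_K$, with $b[\gamma,k]\in B_1$ for $k\in K$.
\item Let $b_n\to b$, and let $g_n\to g$ uniformly, with bounded Lipschitz constants. If $b\star g$ exists, then $b_n\star g_n$ exists for almost all $n$ and converges to it. If the paths $b_n\star g_n$ exist and stay in a compact set, then $b\star g$ exists.
\item Let $\gamma_n$ be tame at $b$, let $b_n\to b$, and let $m_n$ be bounded with $m_n.o=\gamma_n(1)$. Then $b_n[\gamma_n,m_n]$ and $b[\gamma_n,m_n]$ exist for almost all $n$ and converge to the same frame.
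\end{enumerate}
\end{lemma}

\begin{Pf}
Part (1) is local existence for ordinary differential equations. In (2), the functions $g_n^{-1}g_n'$ converge weakly and enter the equation linearly. The claims then follow from the Arzel\`a--Ascoli theorem and uniqueness of solutions. For (3), apply (2) to the horizontal lifts of the $\gamma_n$ to $K$, parametrized with constant speed.
\end{Pf}

\subsubsection{Semialgebraic sets}

The spaces $X$ and $G/P$ are compact semialgebraic manifolds, and $G$ acts on them semialgebraically. We use three facts.

\begin{itemize}
\item[(S1)] In a fixed semialgebraic family of paths, length is at most a constant times diameter. This is because each coordinate function has a bounded number of intervals of monotonicity. In particular, the arcs $t\mapsto ge^{tY}.o$, for $g\in G$ and $Y\in\lien$, have uniformly bounded length.
\item[(S2)] Given a semialgebraic family of sets, there is a semialgebraic family of paths which suffices to join any two points of a connected component of any member, inside that component. This follows from Hardt's triviality theorem \cite[sec 9.3]{bcr}.
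\item[(S3)] A bounded semialgebraic set is a finite union of subsets on each of which the inner distance is at most a constant times the ambient distance (Kurdyka \cite{kurdyka}). Hence, for each $\eps>0$, it contains a finite subset to which every point can be joined, within the set, by a path of length less than $\eps$.
\end{itemize}

\subsection{Contraction and the main question}

In rank one, a contracting sequence of automorphisms kills the curvature for local reasons. This fails in higher rank. The metric
$$2\,dx_1dx_2+2\,dx_3dx_4+x_3^2\,dx_1^2$$
on $\BR^4$ is not conformally flat, yet $\operatorname{diag}(\lambda,\lambda^3,\lambda,\lambda^3)$ is a homothety for every $\lambda>0$. The examples of \cite{frances.pq} are built from such metrics. Moreover, even when contraction does give flatness on an open set, a smooth geometry could still be curved elsewhere.

\medskip
{\bf Main Question}: \emph{Which closed parabolic geometries admit automorphisms that contract all directions at some point by an arbitrarily large factor?}

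\subsection{Results}

Below, $\|D_xf\|$ is the operator norm for any Riemannian metric on $M$.

\begin{theorem}\label{thm.main}
Let $(M,B,\om)$ be a parabolic geometry on a closed, connected manifold, with $\lieg$ simple. Suppose that
$$\inf\{\,\|D_xf\| \ :\ f\in\Aut(M),\ x\in M\,\}=0 .$$
Then the geometry is standard. If $G/P$ is simply connected, then $M$ is isomorphic to $G/P$.

The same conclusions hold if a sequence of automorphisms converges to a constant map, uniformly on some nonempty open set.
\end{theorem}

The example above shows that compactness is needed. The examples of \cite{frances.klein} and \cite{frances.pq} show that essentiality cannot replace contraction.

For a Riemannian conformal structure, a lower bound for $\|Df^{-1}\|$ is an upper bound for $\|Df\|$. There the theorem says that the conformal group is uniformly Lipschitz unless $M$ is the sphere, which is the core of Ferrand's theorem. In other signatures we obtain the following.

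\begin{corollary}\label{cor.classical}
Let $M$ be closed and connected, of dimension at least $3$. Let $f$ be a diffeomorphism of $M$ with an attracting fixed point.
\begin{enumerate}
\item If $f$ preserves a conformal structure of signature $(p,q)$, then $M$ is conformally covered by the universal cover of $({\bf S}^p\times{\bf S}^q,-g_{{\bf S}^p}\oplus g_{{\bf S}^q})$.
\item If $f$ preserves a nondegenerate, partially integrable almost CR structure of any signature, then $M$ is CR equivalent to the hyperquadric of that signature.
\end{enumerate}
\end{corollary}

Section \ref{sec.applications} contains two further applications. Theorem \ref{thm.fixed} turns several of the local flatness theorems of \cite{cm} into global classifications. Theorem \ref{thm.rank} shows, for all parabolic geometries at once, that actions of abelian groups and of cocompact lattices of maximal rank occur only on standard geometries.

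The proof occupies section \ref{sec.general}. Its starting point is the notion of a stable holonomy sequence, due to Frances \cite{frances.rank1}, \cite{frances.degen}. The key new step, proposition \ref{prop.diameter}, uses compactness to show that the most strongly contracted lines have finite length in $\hat M$. Along such a line the curvature is polynomial in a parallel frame, much as in \cite{mn}. It is also bounded, hence constant, and this forces it to vanish. The last argument is a real counterpart of the use of rational curves by Biswas and McKay \cite{bm}. Finally, we use the inverse sequence to carry the contraction across the boundary of its basin.

\section{General results}\label{sec.general}

\subsection{Stable frames}

Let $\Theta$ be a proper subset of the simple restricted roots. Call a sequence $a_n\in A$ \emph{admissible} of type $\Theta$ if $\alpha(\log a_n)=0$ for $\alpha\in\Theta$, and $\alpha(\log a_n)\to+\infty$ for the other simple roots. It determines a decomposition
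$$\lieg=\lies\oplus\liel\oplus\lieu,\qquad 0\neq\lies\subset\lien,\qquad \lieu\subset\lier,$$
into the subalgebras which $\Ad(a_n)$ contracts, fixes, and expands.

Let $S=\exp\lies$ and $U=\exp\lieu$, and let $L$ be the Levi subgroup of type $\Theta$. Then $Q=LS$ is parabolic, $R=(L\cap R)U$, and $Q\cap R=L\cap R$. The orbit $\CO=Q.o$ is Zariski open in $X$. The \emph{$L$--part} of a path in $Q$ is its image under the projection $Q\to L$.

Fix automorphisms $f_n$ and an admissible sequence $a_n$, and define $F_n:B\to B$ by
$$F_n(b)=f_n(b)a_n^{-1}.$$
Then $F_n^*\om=\Ad(a_n)\om$.

\begin{definition}
A frame $b$ is \emph{stable} if there are $b_n\to b$ such that $F_n(b_n)$ converges to a frame $b'$. It is \emph{good} if, in addition, every path from $o$ in $L.o$ rolls from $b'$. We write $\CW$ for the set of good frames, and $W=\hat\pi(\CW)$.
\end{definition}

The orbit $L.o$ is $R$--invariant, so the condition on $b'$ depends only on $\hat\pi(b')$. We will deduce theorem \ref{thm.main} from the following more general statement.

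\begin{theorem}\label{thm.good}
If there is a good frame, then the geometry is standard on the component of $M$ below it.
\end{theorem}

\begin{lemma}\label{lem.stable}
\begin{enumerate}
\item For $b\in\CW$, the class $\Phi(b)=b'U\in B/U$ does not depend on the choice of $b_n$. Each fiber of $\CW\to W$ is a single $(L\cap R)$--orbit, and $\Phi$ is $(L\cap R)$--equivariant.
\item Let $b\in\CW$, and let $q$ be a path in $Q$ with $L$--part $l$. If $b\star q$ exists, then it lies in $\CW$, and $\Phi(b\star q)=(b'\star l)U$.
\item The set $W$ is open, $\CW$ is a smooth subbundle with $\om(T\CW)=\lieq$, and $\Phi$ is continuous. On $W$, the maps $f_n$ converge locally in $C^1$ to a map $f_\infty$. For small $Y\in\lien$, with component $Y_\liel$ in $\liel$,
$$f_\infty(\hat\pi\exp(b,Y))=\hat\pi\exp(b',Y_\liel).$$
\end{enumerate}
\end{lemma}

\begin{Pf}
Suppose $b_n\to b$ and $\bar b_n\to br$, with $r\in R$, and suppose that both $F_n(b_n)$ and $F_n(\bar b_n)$ converge. Since $\Ad(a_n)$ is bounded on $\lien$, we may replace $\bar b_n$ by $\exp(\bar b_n,Y_n)$, with $Y_n\to0$ in $\lien$, without changing either limit. So we may assume $\bar b_n=b_nl_nu_n$, with $l_n\in L\cap R$, $u_n\in U$, and $l_nu_n\to r$. Then
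$$F_n(\bar b_n)=F_n(b_n)\,l_n\,a_nu_na_n^{-1}.$$
Hence $a_nu_na_n^{-1}$ converges, so $u_n\to1$ and $r\in L\cap R$. Since $F_n$ commutes with $L\cap R$, part (1) follows.

In (2), the paths $b_n\star q$ converge to $b\star q$. Their images under $F_n$ are $F_n(b_n)\star(a_nqa_n^{-1})$. By lemma \ref{lem.roll} these converge to $b'\star l$, which exists because $b$ is good. Paths in $L.o$ roll from every point of $b'\star l$, by concatenation. This proves (2).

Part (3) follows from (1), (2), and the identity
$$F_n(\exp(b_n,Y))=\exp(F_n(b_n),\Ad(a_n)Y).$$
\end{Pf}

\subsection{Stable leaves have finite diameter}

Choose a basis $e_1,\dots,e_d$ of $\lies$ consisting of restricted root vectors, and write $\Ad(a_n)e_j=\eps_{j,n}e_j$. Order it so that $\eps_{1,n}\geq\dots\geq\eps_{d,n}$ for almost all $n$, with $e_d$ in the lowest root space. Let $\lies_j$ be the span of $e_j,\dots,e_d$, and let $S_j=\exp\lies_j$, with $S_{d+1}=\{1\}$. Comparing eigenvalues gives $[\lies,\lies_j]\subset\lies_{j+1}$.

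Fix $b\in\CW$, a frame $b'$ representing $\Phi(b)$, and $z_0=\hat\pi(b)$. Let $C_1$ be the component of $z_0$ in its fiber under $f_\infty$. By lemma \ref{lem.stable}, this is a submanifold of dimension $d$ which is closed in $W$. Over each $z\in C_1$ there is a unique $\tau(z)\in\CW$ with $\Phi(\tau(z))=\Phi(b)$. Near each of its points $\beta$, the set $\tau(C_1)$ is parametrized by $\exp(\beta,Y)$ with $Y\in\lies$ small. Thus
$$\vartheta=\tau^*\om=\sum_j\vartheta^je_j$$
is an $\lies$--valued coframe on $C_1$.

\begin{proposition}\label{prop.leaves}
There are connected submanifolds $C_1\supset\dots\supset C_d$ through $z_0$, closed in $W$, with $\vartheta(TC_j)=\lies_j$. On $C_j$ there is a function $y_j$ with $dy_j=\vartheta^j$ and $y_j(z_0)=0$, and $C_{j+1}$ is a component of $y_j^{-1}(0)$.
\end{proposition}

\begin{Pf}
Choose coordinates $(x_0,x_1,\dots,x_d)$ centered at $\hat\pi(b')$, where $x_0$ takes values in $\liel\cap\lien$. We choose them so that their differentials at the center form the coframe given by $b'$ and the identification $\lieg/\lier\cong\lien$. Put $\eps_{0,n}=1$. Let $N_{j,n}$ be the submanifold defined by
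$$x_i\circ f_n=x_i(f_n(z_0))\qquad\text{for }0\leq i<j .$$

Let $z_n\to z\in C_1$. There are frames $\beta_n\to\tau(z)$ over $z_n$ with $F_n(\beta_n)\to b'u$ for some $u\in U$. Multiplying $\beta_n$ by $a_n^{-1}u^{-1}a_n$, which tends to $1$, we may take $u=1$. Let $\vartheta^0_n,\dots,\vartheta^d_n$ be the coframe at $z_n$ given by $\beta_n$. In the frames $\beta_n$ and $F_n(\beta_n)$, the differential of $f_n$ is $\Ad(a_n)$. Therefore, at $z_n$,
$$d(x_i\circ f_n)=\sum_k(\delta_{ik}+o(1))\,\eps_{k,n}\vartheta_n^k .$$
Suppose $z_n\in N_{j,n}$, and let $\xi_n$ be a unit vector tangent to $N_{j,n}$ at $z_n$. The equations with $i<j$ give $\eps_{i,n}\vartheta^i_n(\xi_n)=o(\eps_{j,n})$ for $i<j$. The equation with $i=j$ then gives
\begin{equation}\label{eq.dphi}
d\varphi_n(\xi_n)=\vartheta^j_n(\xi_n)+o(1),
\quad\text{where}\quad
\varphi_n=\frac{x_j\circ f_n-x_j(f_n(z_0))}{\eps_{j,n}} .
\end{equation}

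We construct the $C_j$ by induction, with the following additional property. Near each point of $C_j$, and for almost all $n$, the set $N_{j,n}$ is a single graph over $C_j$, and these graphs converge to $C_j$ in $C^1$. For $j=1$ this follows from lemma \ref{lem.stable} (3) and the implicit function theorem.

Assume it for $j$. By \eqref{eq.dphi}, the differentials of the $\varphi_n$, read on the local graphs, converge locally uniformly to $\vartheta^j$. Consider the points $z\in C_j$ such that $\varphi_n(z_n)$ has a finite limit for one, hence every, sequence $z_n\in N_{j,n}$ tending to $z$. They form an open and closed subset of $C_j$, which contains $z_0$. The limit therefore defines a function $y_j$ on all of $C_j$, with $dy_j=\vartheta^j$. The convergence is locally $C^1$, and $N_{j+1,n}$ is the zero set of $\varphi_n$ on $N_{j,n}$. The implicit function theorem completes the induction.
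\end{Pf}

Note that a path in $B$ which starts in $\tau(C_j)$ and has development in $S_j$ stays in $\tau(C_j)$. Indeed, it stays in $\tau(C_1)$ by lemma \ref{lem.stable} (2), and then $y_1,\dots,y_{j-1}$ are successively constant along it.

The next lemma says that $W$ cannot be thin near its boundary.

\begin{lemma}\label{lem.thick}
For each compact $\mathcal K\subset G$ there is a compact $W'\subset W$ with the following property. Let $1\leq j\leq d+1$, and suppose that $w\in\CW$, $r\in R$, and $s\in S_j$ satisfy $wr\in B_K$ and $sr\in\mathcal K$. Then there is a path $\sigma$ in $S_j$ such that $w\star\sigma$ exists, and its projection to $\hat M$ has length at most $1$ and ends in $W'$.
\end{lemma}

\begin{Pf}
Put $g=sr$. Apply (S3) to the set $S_j.o$, with $\eps$ small in terms of $\mathcal K$. We obtain a finite set $E\subset S_j.o$, independent of $w$, $r$, and $s$, and a path $\eta(t)=s\sigma(t).o$ of length less than $\eps$ from $s.o$ to $E$. Here $\sigma$ is a path in $S_j$ starting at $1$.

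The path $\gamma=g^{-1}\eta=r^{-1}\sigma.o$ has length less than $\eps_0$, so it rolls from $wr$. By \eqref{eq.rules}, this means that $w\star\sigma$ exists. For $\eps$ small enough, its projection has length at most $1$. It ends below a frame $\beta=(wr)[\gamma,k]\in B_1$, where $k\in K$.

The element $gk$ lies in a fixed compact set, and $gk.o\in E\subset\CO$. So there is a uniform $\delta>0$ such that, for $Y\in\lien$ with $|Y|<\delta$, the frame $\exp(\beta,Y)$ exists and the path $gke^{tY}.o$, $0\leq t\leq1$, lies in $\CO$. Then $\hat\pi\exp(\beta,Y)$ is reached by rolling a path in $\CO$ from $w$. It belongs to $W$ by lemma \ref{lem.stable} (2). Since $B_1$ is compact, these points cover a ball of uniform radius $\delta'$ about $\hat\pi(\beta)$. Let $W'$ be the set of points whose open $\delta'$--ball lies in $W$.
\end{Pf}

For $j=1$ the lemma applies at every point of $W$, with $\mathcal K=K$. Indeed, $G=QK=(L\cap R)SK$. So if $wr\in B_K$, we can write $r=ls^{-1}k$ and replace $w$ and $r$ by $wl$ and $l^{-1}r$.

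\begin{proposition}\label{prop.diameter}
For $1\leq j\leq d$, the following hold.
\begin{enumerate}
\item The manifold $C_j$ has finite diameter for the length metric induced from $\hat M$.
\item For each $T$ there is a compact subset of $C_j$ to which every $z\in C_j$ with $|y_j(z)|\leq T$ can be joined by a path of length at most $1$ in a level set of $y_j$.
\end{enumerate}
\end{proposition}

\begin{Pf}
By the observation just made, every point of $C_1$ is at inner distance at most $1$ from $W'\cap C_1$. This set is compact, because $C_1$ is closed in $W$. As $C_1$ is connected, (1) holds for $j=1$.

Assume (1) for $j$, and let $|y_j(z)|\leq T$. Join $z_0$ to $z$ by a path in $C_j$ of uniformly bounded length. The development of its lift by $\tau$ ends at some $q\in S_j$. Since $dy_j=\vartheta^j$, we have $q=\exp(y_j(z)e_j)\,s$ with $s\in S_{j+1}$.

The horizontal lift of the same path to $B_K$ runs from a fixed frame $br_0$ to a frame $\tau(z)r$. Its development ends at $r_0^{-1}qr$, which is therefore bounded. Hence $sr$ lies in a compact set independent of $z$. Lemma \ref{lem.thick}, applied to $w=\tau(z)$ and $S_{j+1}$, gives (2) for $j$.

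If $j<d$, then (2) with $T=0$ gives (1) for $j+1$, since $C_{j+1}$ is connected and closed in $C_j$.
\end{Pf}

For $j=d$, part (2) says that the local diffeomorphism $y_d:C_d\to\BR$ is proper. Thus \emph{the curve $\exp(b,te_d)$ is defined for all $t\in\BR$, and its projection to $\hat M$ has finite length.}

\subsection{Vanishing of the curvature}

\begin{proposition}\label{prop.flat}
The curvature vanishes over $W$.
\end{proposition}

\begin{Pf}
Identify $\lieg^*$ with $\lieg$ by the Killing form. Let $\mathcal I$ be the set of smooth $R$--equivariant functions $\psi:B\to\lieg^{\otimes m}$, for all $m$, which are invariant under every $f_n$. It contains $\ka$. If it contains $\psi$, then it contains the function $\mathcal D\psi$ defined by $(\mathcal D\psi)(Y)=\tilde Y\psi$. Put
$$\nabla_Y\psi=\tilde Y\psi+Y\cdot\psi .$$

Let $b\in\CW$, $v=e_d$, and $c(t)=\exp(b,tv)$. For $\psi\in\mathcal I$ we have $\psi\circ F_n=a_n\cdot\psi$, and so
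$$\tilde v^{\,m+1}\psi=\eps_{d,n}^{\,m+1}\;a_n^{-1}\cdot(\tilde v^{\,m+1}\psi)\circ F_n .$$
The largest eigenvalue of $a_n^{-1}$ on $\lieg^{\otimes m}$ is $\eps_{d,n}^{-m}$. Each frame $c(t)$ is stable, so in the limit $\tilde v^{\,m+1}\psi$ vanishes along $c$. Since $v$ is nilpotent, $e^{tv}\cdot\psi(c(t))$ is a polynomial in $t$.

The projection of $c$ has finite length. It therefore has a lift $c(t)r(t)$ to $B_K$ for which $e^{tv}r(t)$ is bounded. Then
$$e^{tv}\cdot\psi(c(t))=e^{tv}r(t)\cdot\psi(c(t)r(t))$$
is bounded, hence constant. Thus $\nabla_v\psi(b)=0$.

Let $\mathfrak d$ be the space of all $Y\in\lieg$ with $\nabla_Y\psi(b)=0$ for every $\psi\in\mathcal I$. Take $Y\in\mathfrak d$ and $Z\in\lier$. Equivariance gives $\tilde Z\psi=-Z\cdot\psi$ everywhere. So at $b$,
$$0=(\nabla_Y\mathcal D\psi)(Z)=\tilde Y\tilde Z\psi+Y\cdot\tilde Z\psi-\widetilde{[Y,Z]}\psi=-\nabla_{[Y,Z]}\psi .$$
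Hence $\mathfrak d$ is an $\lier$--submodule containing $v$. Since $[\lien,v]=0$, the $\lier$--submodule generated by $v$ is an ideal. As $\lieg$ is simple, $\mathfrak d=\lieg$.

By equivariance, $Y\cdot\ka=-\tilde Y\ka$ over $W$ for all $Y\in\lieg$. So the values of $\ka$ over $W$ span a $\lieg$--submodule of $\Lambda^2\lieg^*\otimes\lieg$. The elements of $\lieg$ whose insertion annihilates this submodule form an ideal. This ideal contains $\liep$, so it is $\lieg$, and $\ka=0$ over $W$.
\end{Pf}

\subsection{Rolling up to the boundary}

\begin{proposition}\label{prop.complete}
Let $b\in\CW$.
\begin{enumerate}
\item The path $b\star q$ exists for every path $q$ in $Q$ starting at $1$.
\item Suppose the $L$--part of $q$ has length at most $T$, for a fixed left-invariant metric. Suppose $m$ lies in a compact set $\mathcal K$, and $m.o=q(1).o$. Then $b[q.o,m]$ lies in a compact set depending only on $b$, $T$, and $\mathcal K$.
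\item Let $q_n$ and $m_n$ be as in (2), with $T$ and $\mathcal K$ fixed. Let $m=\lim m_n$ and $\beta=\lim b[q_n.o,m_n]$. Then $\beta\star(m^{-1}\lambda m)$ exists for every path $\lambda$ in $L$ starting at $1$.
\end{enumerate}
\end{proposition}

\begin{Pf}
By proposition \ref{prop.flat}, the map $Y\mapsto\tilde Y$ is a homomorphism from $\lieq$ to the vector fields on $\CW$. We use Palais's theorem \cite{palais}: a finite-dimensional Lie algebra of vector fields which is generated by complete fields integrates to an action of the simply connected group.

Assume, by descending induction, that $\lies_{j+1}$ integrates to a right action of $S_{j+1}$ on $\CW$. Along the integral curve of $\tilde e_j$ through $b$ we have $y_j=t$. By proposition \ref{prop.diameter} (2), a point of this curve with $|t|\leq T$ has the form $w\cdot s$, where $s\in S_{j+1}$ and $w$ lies in a fixed compact set. The integral curve through $w\cdot s$ is
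\begin{equation}\label{eq.continue}
t\mapsto\exp(w,tY)\cdot(e^{-tY}se^{tY}),
\end{equation}
with $Y=e_j$, and it is defined for a uniform time. As $b$ was arbitrary, $\tilde e_j$ is complete on $\CW$. We conclude that $S$ acts on $\CW$.

Now let $Y\in\liel$. By lemma \ref{lem.stable} (2), the map $\Phi$ is bounded along the integral curve of $\tilde Y$ through $b$, on bounded time intervals. By lemma \ref{lem.thick} with $j=1$, each point of this curve has the form $w\cdot s$, with $s\in S$ and $\hat\pi(w)\in W'$. Since $\Phi(w)=\Phi(w\cdot s)$ is bounded and $L\cap R$ acts properly on $B/U$, the frame $w$ lies in a fixed compact set. So \eqref{eq.continue} again shows that $\tilde Y$ is complete. Hence $\lieq$ integrates to an action on $\CW$, and (1) follows.

If $b\cdot s=b$ with $s\in S_j$, then the existence of $y_j$ forces $s\in S_{j+1}$. So $S$ acts freely, and the development of any path in $\tau(C_1)$ from $b$ to $b\cdot s$ ends at $s$. Since $C_1$ has finite diameter, there is $r\in R$ with $(b\cdot s)r\in B_K$ and with $sr$ in a compact set independent of $s$. It follows that every sequence of paths in $S.o$ of bounded length is tame at $b$. The same holds at every good frame.

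For (2), take arbitrary sequences $q_n$ and $m_n$ as in the statement, and let $l_n$ be the $L$--part of $q_n$. The frames $w_n=(b\star l_n)(1)$ converge to some $w\in\CW$. Write $l_n(1)^{-1}q_n(1)=e^{Y_n}$ with $Y_n\in\lies$, and put $\sigma_n(t)=e^{tY_n}.o$. Since $\lieq$ integrates to an action,
$$b[q_n.o,m_n]=w_n[\sigma_n,l_n(1)^{-1}m_n].$$
The paths $\sigma_n$ have bounded length by (S1), so they are tame at $w$. The right side converges by lemma \ref{lem.roll} (3). As the sequences were arbitrary, (2) follows.

For (3), put $\beta_n=b[q_n.o,m_n]$, and prolong $q_n$ by the path $\lambda(t)q_n(1)$. Part (2), applied with the elements $\lambda(t)m_n$, shows that the paths $\beta_n\star(m_n^{-1}\lambda m_n)$ stay in a compact set. Now use lemma \ref{lem.roll} (2).
\end{Pf}

\subsection{Crossing the boundary}

Let $w_0\in K$ represent the longest element of the Weyl group. The sequence $a_n^*=w_0^{-1}a_n^{-1}w_0$ is admissible, and its associated groups are
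$$L^*=w_0^{-1}Lw_0\qquad\text{and}\qquad Q^*=w_0^{-1}ULw_0 .$$
All the results above apply to the pair $(f_n^{-1},a_n^*)$, whose set of good frames we denote $\CW^*$. The set $\CO'=ULw_0.o$ is open and dense in $X$.

\begin{lemma}\label{lem.reverse}
Let $b\in\CW$, with $b_n\to b$ and $b_n'=F_n(b_n)\to b'$. There is a neighborhood $V$ of $o$ in $X$ with the following properties.
\begin{enumerate}
\item Every path $\gamma$ from $o$ in $V$ rolls from $b'$, and the frame $\iota(m)=b'[\gamma,m]$ depends only on $m$.
\item If $m\in ULw_0$ and $m.o\in V$, then $\iota(m)\in\CW^*$.
\end{enumerate}
\end{lemma}

\begin{Pf}
Let $\gamma(t)=e^{tY}.o$ with $Y\in\lien$ small, and suppose $\gamma(1)=m.o$ with $m=ulw_0\in ULw_0$. Then $b'_n[\gamma,m]\to b'[\gamma,m]$. By \eqref{eq.rules},
$$f_n^{-1}(b'_n[\gamma,m])\,(a_n^*)^{-1}=b_n[a_n^{-1}\gamma,m_n],
\qquad m_n=(a_n^{-1}ua_n)\,lw_0\to lw_0 .$$
Now $a_n^{-1}\gamma=q_n.o$, where $q_n(t)=a_n^{-1}e^{tY}a_n$ is a path in $Q$ whose $L$--part does not depend on $n$. By (S1) and proposition \ref{prop.complete} (2), the paths $a_n^{-1}\gamma$ are tame at $b$. So the frames above converge, and $b'[\gamma,m]$ is stable for $(f_n^{-1},a_n^*)$. It is good by proposition \ref{prop.complete} (3), because $(lw_0)^{-1}L(lw_0)=L^*$.

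Since $\CO'$ is dense, proposition \ref{prop.flat} now shows that $\ka$ vanishes near $\hat\pi(b')$. A flat geometry is locally isomorphic to the model. This gives (1), and then (2) follows from the first paragraph.
\end{Pf}

\begin{proposition}\label{prop.cross}
Let $b\in\CW$, and let $\gamma(t)=re^{tY}.o$, with $r\in R$ and $Y\in\lien$. Suppose $\gamma|_{[0,t]}$ rolls from $b$, and $\gamma(t)=m.o$ with $m\in Q$. Then $b[\gamma|_{[0,t]},m]\in\CW$.
\end{proposition}

\begin{Pf}
Since $\CO$ is Zariski open, $\gamma$ leaves $\CO$ at only finitely many times. Between these times, the conclusion propagates by lemma \ref{lem.stable}. It remains to pass one such time $t_0$.

\emph{Normalization.} The set of $g\in G$ with $g\gamma(t_0)\in\CO'$ is dense and invariant under left multiplication by $UL$. It meets the open set $UQ$, so it contains some $q\in Q$. Choose $t_-<t_0<t_+$ close to $t_0$, such that $\eta=q\gamma|_{[t_-,t_+]}$ lies in $\CO'$. Multiplying $q$ on the left by an element of $L$, we may assume $\eta(t_-)=e^{Y_0}.o$ with $Y_0\in\lies$. Put
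$$\bar b=b[\gamma|_{[0,t_-]},q^{-1}e^{Y_0}]\cdot e^{-Y_0}\in\CW .$$
Let $\Gamma$ be the path $e^{tY_0}.o$, $0\leq t\leq1$, followed by $\eta$. Then $\bar b[\Gamma,m]=b[\gamma|_{[0,t_+]},q^{-1}m]$. So we must show that $\bar b[\Gamma,m]$ is good when $m\in Q$ and $m.o=\eta(t_+)$. Take $b_n\to\bar b$ with $b_n'=F_n(b_n)\to b'$, and let $V$ and $\iota$ be as in lemma \ref{lem.reverse}.

\emph{The paths $a_n\Gamma$ are tame at $b'$.} Their lengths are bounded by (S1), and their first parts shrink to $o$. To treat the second parts, write $\eta(t)=u(t)l(t)w_0.o$, with $u$ and $l$ paths in $U$ and $L$. For $a\in A$ centralizing $L$, put
$$g(a,t)=au(t)a^{-1}\,l(t)\,w_0,\qquad\text{so that}\qquad g(a,t).o=a\eta(t).$$
Fix such an element $a_0$ which contracts $\lies$ strongly enough. Then, for almost all $n$, the point $a\eta(t_-)=\exp(\Ad(a)Y_0).o$ lies in $V$ for every $a$ on the segment in $A$ from $a_0$ to $a_n$. Put $g_0=g(a_0,t_-)$ and $\beta=\iota(g_0)\in\CW^*$.

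Let $q_n$ be the path $g_0^{-1}g(a,t)$ obtained by first moving $a$ from $a_0$ to $a_n$, and then moving $t$ from $t_-$ to $t_+$. It is a path in $Q^*$, and its $L^*$--part does not depend on $n$. During the first stage, $g(a,t_-).o$ stays in $V$. So when we roll $q_n.o$ from $\beta$, and when we roll $a_n\Gamma$ from $b'$, we arrive over $a_n\eta(t_-)$ with the same frames, namely those given by $\iota$. From there on, the two rollings coincide. Proposition \ref{prop.complete}, applied to $\beta\in\CW^*$, shows that $a_n\Gamma$ is tame at $b'$.

\emph{Conclusion.} The elements $m_n=a_nma_n^{-1}$ converge to some $m_L\in L$. We have $b_n[\Gamma,m]\to\bar b[\Gamma,m]$ and
$$F_n(b_n[\Gamma,m])=b_n'[a_n\Gamma,m_n].$$
By lemma \ref{lem.roll} (3), the right side converges to
$$c=\lim b'[a_n\Gamma,m_n]=\lim\beta[q_n.o,\,g_0^{-1}m_n].$$
Thus $\bar b[\Gamma,m]$ is stable. By proposition \ref{prop.complete} (3), the path $c\star\lambda$ exists for every path $\lambda$ in the group $m_L^{-1}g_0L^*g_0^{-1}m_L$. This group has the form $u'Lu'^{-1}$ with $u'\in U$, so its orbit through $o$ is $L.o$. Hence $\bar b[\Gamma,m]$ is good.
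\end{Pf}

\begin{Pf}[Proof of theorem \ref{thm.good}]
There are $\delta,\delta'>0$ such that, for every $\beta\in B_K$, the points $\hat\pi\exp(\beta,Y)$ with $Y\in\lien$ and $|Y|<\delta$ cover the $\delta'$--ball about $\hat\pi(\beta)$. Suppose $\beta=br$ with $b\in\CW$. For a dense set of $Y$ we have $re^Y.o\in\CO$, and then $\hat\pi\exp(\beta,Y)\in W$ by proposition \ref{prop.cross}. So $\overline W$ contains the $\delta'$--neighborhood of $W$. It is therefore a union of components of $\hat M$. Let $\hat M_0$ be one of them. By proposition \ref{prop.flat}, it is flat.

Next we show that every arc $\gamma$ as in proposition \ref{prop.cross} rolls from $b\in\CW$. Suppose that $\gamma|_{[0,t]}$ does for all $t<T$. For some $t_1<T$, we can write $\gamma(t)=s(t)l(t).o$ on $[t_1,T)$, with $s(t)\in S$ and $l(t)\in L\cap K$. The arc $l(t).o$ is semialgebraic, so it has finite length, and we can choose $l$ of finite length. By proposition \ref{prop.cross}, the frame $b[\gamma|_{[0,t_1]},s(t_1)l(t_1)]$ is good. By proposition \ref{prop.complete} (2), the frames $b[\gamma|_{[0,t]},k]$ with $k\in K$ stay bounded as $t\to T$. So the rolling continues past $T$.

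Thus $\exp(\beta,Y)$ is defined for all $Y\in\lien$ and all frames $\beta$ over $W$. Consider the developing map from the universal cover of $\hat M_0$ to $X$, and pull back the metric of $X$. At a point over $W$, choose a frame which develops to some $k\in K$. Exponentiating $\lien$ from this frame gives a section of the developing map over $k\exp(\lien).o$. This set contains a ball of fixed radius about $k.o$. The points over $W$ are dense, so the pulled-back metric is complete, and the developing map is a covering.

Therefore every path in $X$ rolls from every frame over $\hat M_0$, and the fields $\tilde Y$ are complete there. By $P$--equivariance, flatness and completeness hold over the whole component of $M$ below $\hat M_0$.
\end{Pf}

\subsection{From contraction to a good frame}

In this subsection, paths lie in $G/P$. Let $G_-=\exp\lieg_-$. We identify both $\lieg_-$ and $G_-$ with the dense open set $G_-.o$. A \emph{cell} is a translate $gG_-.o$.

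\begin{lemma}\label{lem.kak}
Let $p_n\in P$, with $\Ad(p_n)\to0$ on $\lieg/\liep$. Then $p_n=k_na_nh_n$, where $k_n\to k\in P$, $h_n\to h\in G$, and $a_n$ is admissible with $\lieg_-\subset\lies$. In particular, $p_n$ converges to the constant map $o$, locally uniformly on the cell $h^{-1}G_-.o$.
\end{lemma}

\begin{Pf}
Take a Cartan decomposition of $p_n$, and let $\Theta$ be the set of simple roots which stay bounded on its middle factor. Absorb the corresponding bounded part into the right factor. This gives $p_n=k_na_nh_n$, with $k_n$ and $h_n$ convergent.

By duality, $\Ad(p_n^{-1})\to0$ on $\liep_+$. Hence $\Ad(k^{-1})\liep_+\subset\lieu$, and in particular $\Theta$ is proper. Taking orthogonal complements for the Killing form gives $\Ad(k^{-1})\liep\supset\liel\oplus\lieu\supset\lier$. Conjugate parabolic subalgebras containing $\lier$ are equal. So $k\in P$ and $\liep_+\subset\lieu$, whence $\lieg_-\subset\lies$.
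\end{Pf}

The point $o$ may lie on the boundary of this cell. We need to reach the cell by short paths whose images are also short.

\begin{lemma}\label{lem.reach}
In the situation of lemma \ref{lem.kak}, there are a point $y\in h^{-1}G_-.o$ and paths $\gamma_n$ from $o$ to $y$ such that, for almost all $n$, both $\gamma_n$ and $p_n\gamma_n$ have length less than $\eps_0$.
\end{lemma}

\begin{Pf}
Let $\delta_\rho\in A$ act on $\lieg_{-j}$ by $\rho^j$. Let $G_0$ be the Levi subgroup of $P$. Choose a $(K\cap G_0)$--invariant Euclidean norm on $\lieg_-$ for which the grading is orthogonal, and let $\mathbb B$ be its open unit ball.

We claim that there is $c\in(0,1)$ with the following property. If $\Omega$ is a component of the intersection of $G_-$ with a cell, then for all large $\rho$, the set $\delta_\rho^{-1}\Omega\cap\mathbb B$ contains a closed ball of radius $c$.

Put $P_-=G_0G_-$. By the Bruhat decomposition, $G$ is a finite union of sets $P_-wP_-$, with $w$ normalizing $A$. Each group $G_0\cap wP_-w^{-1}$ is parabolic in $G_0$. So every cell has the form $\nu k'wG_-.o$, with $\nu\in G_-$ and $k'\in K\cap G_0$. The set $G_-\cap wG_-.o$ has finitely many components, and each is open and invariant under the $\delta_\rho$. For suitable $c$, each of them, for each $w$, contains a ball of radius $2c$ inside $\mathbb B$. The element $k'$ preserves $\mathbb B$ and the norm, and $\delta_\rho^{-1}\nu\delta_\rho\to1$ as $\rho\to\infty$. The claim follows.

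Let $V=\delta_\theta\mathbb B$ with $\theta$ small, and let $\Sigma_n$ be the component of $o$ in $V\cap p_n^{-1}V$. Let $\rho_n>0$ be the largest $\rho\leq\theta$ for which $\delta_\rho^{-1}\Sigma_n\cap\mathbb B$ contains an open ball of radius $c$.

Suppose $\rho_n\to0$. Lemma \ref{lem.kak} applies to $p_n\delta_{\rho_n}$, so this sequence converges to $o$ locally uniformly on some cell. The balls of radius $c$ converge, and cells are dense. So this cell contains a point $y_0\in\mathbb B$ which lies in $\delta_{\rho_n}^{-1}\Sigma_n$ for almost all $n$. Let $\Omega$ be the component of $y_0$ in the intersection of the cell with $G_-$.

By the claim, there are $\rho>1$, a closed ball $\mathbb B'\subset\mathbb B$ of radius $c$, and a compact connected set $E\subset\Omega$ containing $y_0$ and $\delta_\rho\mathbb B'$. For almost all $n$, both $\delta_{\rho_n}E$ and $p_n\delta_{\rho_n}E$ lie in $V$. Then $\delta_{\rho_n}E\subset\Sigma_n$, which contradicts the maximality of $\rho_n$.

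So $\lim\rho_n>0$, and some nonempty open set lies in $\Sigma_n$ for almost all $n$. Choose $y$ in its intersection with $h^{-1}G_-.o$. Join $o$ to $y$ in $\Sigma_n$ by a path $\gamma_n$ given by (S2). Both $\gamma_n$ and $p_n\gamma_n$ lie in $V$, and they belong to a semialgebraic family independent of $n$ and $\theta$. By (S1), their lengths are less than $\eps_0$ if $\theta$ was chosen small enough.
\end{Pf}

\begin{Pf}[Proof of theorem \ref{thm.main}]
Suppose $\|D_{x_n}f_n\|\to0$. Choose $b_n\in B_K$ over $x_n$, and write $f_n(b_n)=b_n'p_n$ with $b_n'\in B_K$ and $p_n\in P$. Then $\Ad(p_n)\to0$ on $\lieg/\liep$. Apply lemmas \ref{lem.kak} and \ref{lem.reach}. Write $h_ny=\nu_n.o$ with $\nu_n\in G_-$ convergent, and put $\beta_n=b_n[\gamma_n,h_n^{-1}\nu_n]$. By \eqref{eq.rules},
$$f_n(\beta_n)a_n^{-1}=b_n'[\,p_n\gamma_n,\ k_na_n\nu_na_n^{-1}\,].$$
By lemma \ref{lem.roll} (1), both $\beta_n$ and these frames are bounded. So $\beta=\lim\beta_n$ is stable. Since $\lieg_-\subset\lies$, we have $\liel\subset\liep$. Paths in $P$ roll from every frame, so $\beta$ is good. By theorem \ref{thm.good}, the geometry is standard.

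Now suppose instead that $f_n$ converges to a constant, uniformly near $x$. Take $b_n=b\in B_K$ over $x$, and define $b_n'\to b'$ and $p_n$ as before. Let $Y_n$ be any sequence in a small ball about $0$ in $\lieg_-$. The arcs $p_ne^{tY_n}.o$ have bounded length. They roll from $b_n'$ to the paths $f_n(\pi\exp(b,tY_n))$, which converge uniformly to a point. Their horizontal lifts to $K$, parametrized with constant speed, converge to a path $g$.

If $g.o$ is constant on $[0,t]$, then $b'\star g$ exists slightly beyond $t$. By lemma \ref{lem.roll} (2), its projection to $M$ is constant, so $g.o$ is constant slightly beyond $t$. Hence $g.o\equiv o$. This shows that $p_n\to o$ uniformly near $o$.

Write $p_n=k_na_nh_n$ as in the first paragraph of the proof of lemma \ref{lem.kak}. On $\lieg_-$, the maps $a_n$ converge to the projection onto $\lieg_-\cap\liel$. This limit is constant on an open set, so $\lieg_-\subset\lies$. Choose a small $Y\in\lieg_-$ with $y=e^Y.o\in h^{-1}G_-.o$, and let $\gamma_n(t)=e^{tY}.o$. By (S1), the length of $p_n\gamma_n$ tends to $0$. The first paragraph of the present proof now applies without change.

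Finally, return to the original manifold $M$. On any fixed ball in $\lieg_-$, the map $Y\mapsto\pi\exp(\beta_n,Y)$ is injective for almost all $n$. Indeed, its composition with $f_n$ is $Y\mapsto\pi\exp(F_n(\beta_n),\Ad(a_n)Y)$. The $C^1$ limit $Y\mapsto\pi\exp(\beta,Y)$ is a local diffeomorphism, by flatness, so it is injective too. If $G/P$ is simply connected, then the covering $G/P\to M$ is injective on a dense cell. It is therefore an isomorphism.
\end{Pf}

\section{Applications}\label{sec.applications}

Throughout this section, $M$ is closed and connected, and $\lieg$ is simple.

\subsection{Conformal and CR structures}

\begin{Pf}[Proof of corollary \ref{cor.classical}]
These structures are equivalent to normal parabolic geometries with $\lieg=\mathfrak{so}(p+1,q+1)$ and $\lieg=\mathfrak{su}(p+1,q+1)$, respectively \cite[secs 4.1.2, 4.2.4]{cs}. The iterates of $f$ converge to a constant, uniformly near the fixed point, so theorem \ref{thm.main} applies. The hyperquadric $({\bf S}^{2p+1}\times{\bf S}^{2q+1})/{\bf S}^1$ is simply connected.
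\end{Pf}

\subsection{Higher order fixed points}

An infinitesimal automorphism $\eta$ has a \emph{higher order fixed point} at $\pi(b_0)$ if its isotropy $Z=\om_{b_0}(\eta)$ lies in $\liep_+$.

\begin{theorem}\label{thm.fixed}
Suppose $\eta$ has a higher order fixed point with isotropy $Z$. Suppose $Z$ belongs to an $\mathfrak{sl}_2$--triple whose semisimple element $H$ lies in $\lieg_0$ and has only negative eigenvalues on $\lieg_-$. Then $M$ is standard. This applies in the following cases:
\begin{enumerate}
\item almost Grassmannian structures of type $(2,n)$, with $Z$ of rank two;
\item almost quaternionic structures, with any $Z\neq0$;
\item all parabolic contact structures, with $0\neq Z\in\lieg_2$;
\item partially integrable almost CR structures, with $Z$ non-null on the contact distribution.
\end{enumerate}
\end{theorem}

\begin{Pf}
Let $\varphi^t$ be the flow of $\eta$. By \cite[prop 2.12]{cm}, for small $s>0$ there is a convergent path of frames $b(t)$ such that
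$$\varphi^t(b(t))\,e^{-\log(1+st)H}\to b_0\qquad\text{as }t\to\infty .$$
So the differential of $\varphi^t$ at $\pi(b(t))$ tends to zero, and theorem \ref{thm.main} applies. The required triples in cases (1)--(4) are exhibited in \cite[sec 3]{cm}.
\end{Pf}

Cases (2) and (4) were obtained by other methods in \cite{erickson}, where noncompact manifolds are also treated.

\subsection{Actions of maximal rank}

Let $\rk\lieg=\dim\liea$ denote the real rank. Part (2) below extends the theorems of Pecastaing \cite{pec1}, \cite{pec2} from conformal and projective structures to all parabolic geometries. The way of finding a contracting direction follows his strategy.

\begin{theorem}\label{thm.rank}
\begin{enumerate}
\item Let $\BZ^k$ or $\BR^k$ act on $M$ by automorphisms, and let $\mu$ be an ergodic invariant probability measure. Then the span of the Lyapunov functionals of $\mu$ has dimension at most $\rk\lieg$. If equality holds, then $M$ is standard.
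\item Let $J$ be the group of real points of a simply connected, almost simple algebraic $\BR$--group of real rank at least $2$. Let $\Lambda<J$ be a cocompact lattice, and let $\Lambda\to\Aut(M)$ be a homomorphism whose image is not relatively compact. Then $\rk J\leq\rk\lieg$. If equality holds, then $M$ is standard.
\end{enumerate}
\end{theorem}

\begin{Pf}
(1) By amenability, $\mu$ lifts to an ergodic invariant measure on $\hat M$. A Borel section of $B_K\to\hat M$ gives a cocycle with values in $R$. The mean of the logarithm of its $A$--component is a linear map $\lambda:\BR^k\to\liea$.

The action of $R$ on $\lieg/\liep$ is block triangular. Its diagonal blocks are orthogonal maps multiplied by the characters $e^\alpha$, where $\alpha$ runs over the roots of $\lieg_-$. So the Lyapunov functionals are the $\alpha\circ\lambda$, and the inequality follows. If equality holds, then $\lambda$ is onto. The cone on which all the $\alpha\circ\lambda$ are negative is then open and nonempty, so it contains a point of $\BZ^k$. For the corresponding automorphism $f$, we have $\|D_xf^n\|\to0$ at almost every $x$. Now apply theorem \ref{thm.main}.

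(2) Let $A_J$ be a maximal connected split abelian subgroup of $J$. Choose an $A_J$--invariant ergodic probability measure $\mu$ on the suspension $(J\times M)/\Lambda$ which projects to Haar measure on $J/\Lambda$. We claim that its fiberwise Lyapunov functionals span $\liea_J^*$.

Suppose instead that they all vanish on some $H\neq0$ in $\liea_J$. By \cite[prop 5.1]{brhw}, the measure $\mu$ is invariant under the root group of every restricted root which is not positively proportional to a fiberwise Lyapunov functional. This includes all roots which do not vanish on $H$. Their root groups generate $J$, so $\mu$ is $J$--invariant.

The principal bundle $(J\times B)/\Lambda$ gives a cocycle over $(J,\mu)$ with values in the algebraic group $N_{\Aut(\lieg)}(\liep)$, bounded over compact subsets of $J$. By Zimmer's cocycle superrigidity theorem, in the form given in \cite{fm}, it is cohomologous to the product of a continuous homomorphism $\varrho$ and a cocycle with values in a compact group centralizing $\varrho(J)$.

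If $\varrho$ is nontrivial, then it acts nontrivially on $\lieg/\liep$, because the kernel of the action of $\liep$ on this space is nilpotent. Its weights are the fiberwise Lyapunov functionals, and they span $\liea_J^*$. This is a contradiction. If $\varrho$ is trivial, then $J$ preserves a probability measure on $(J\times B)/\Lambda$, so $\Lambda$ preserves one on $B$. Since $\Aut(M)$ acts properly on $B$, the image of $\Lambda$ is then relatively compact. This is also a contradiction, and the claim is proved.

Now apply the argument of (1) to the action of $A_J$ on $(J\times\hat M)/\Lambda$. It gives $\rk J\leq\rk\lieg$. In the case of equality, it gives an element of $A_J$ whose fiberwise exponents are all negative. Since $J/\Lambda$ is compact, following a typical orbit of this element yields $x\in M$ and a sequence $f_n$ in the image of $\Lambda$ with $\|D_xf_n\|\to0$. Theorem \ref{thm.main} completes the proof.
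\end{Pf}

\end{document}
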